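# Integrating Guillemin's infinitesimal Zollfrei deformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Lorentzian metric is Zollfrei if its light rays form a fibration by circles. We prove that every infinitesimal Zollfrei deformation of compactified Minkowski space $M_{2,1}$ is tangent to a smooth family of Zollfrei metrics. The same holds at every stationary Zollfrei metric on a closed 3-manifold, for arbitrary time-dependent deformations. As applications we obtain Zollfrei metrics without conformal Killing fields, and we show that the Lorentzian analogue of Green's wiedersehen theorem is false in dimension $2+1$.

## 1. Introduction

Let $(M,g)$ be a closed connected Lorentzian 3-manifold. All objects are smooth. The lifts of the null geodesics foliate the bundle of null lines in $T^*M$. Following Guillemin [G89], we call $g$ **Zollfrei** if this foliation is a fibration by circles. Its base $N$ is the 3-manifold of light rays. The basic example is
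$$M_{2,1}=(\mathbb R\times S^2)/\langle\iota\rangle,\qquad \iota(t,x)=(t+\pi,-x),\qquad g=-dt^2+g_{S^2}.$$

The null geodesics of a Zollfrei metric are periodic in their affine parameter (see §3). Giving them period 1, we define the light ray transform
$$L:C^\infty(M;S^2T^*M)\to C^\infty(N),\qquad Lh(\gamma)=\int_0^1h(\dot\gamma,\dot\gamma)\,dt .$$

A **Zollfrei deformation** is a smooth family $g_s$ of Zollfrei metrics whose fibrations depend smoothly on $s$. Its derivative $h$ at $s=0$ satisfies $Lh=0$. To see this, differentiate $\int g_s(\dot\gamma_s,\dot\gamma_s)\,dt=0$ and use that $\gamma_0$ is a critical point of the energy. Elements of $\ker L$ are called *infinitesimal Zollfrei deformations*. The deformation problem asks whether they all come from actual deformations.

### Previous results

Guillemin [G76] solved the corresponding Riemannian problem at the round 2-sphere. LeBrun and Mason [LM] gave a twistor approach, and Ambrozio, Marques and Neves [AMN] extended the theorem to minimal hypersurfaces.

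Guillemin's monograph [G89] is devoted to the Lorentzian problem for $M_{2,1}$ and develops its infinitesimal theory. To my knowledge, the integrability of the infinitesimal deformations has remained open since then, even for $M_{2,1}$.

The Zollfrei 3-manifolds that I know from the literature come from flows on surfaces:

- Zoll surfaces give static examples.
- Suhr [Su] constructed examples on nontrivial circle bundles from constant magnetic fields.
- Asselle, Benedetti and Berti [ABB] constructed nontrivial Zoll magnetic systems on the torus, and Bohr and Paternain [BP] did so in every genus. Such systems give Zollfrei metrics when their action satisfies a rationality condition.

All of these have a timelike conformal Killing field on a finite cover.

### New results

Let $\widetilde M$ be the smallest cover of $M$ that is orientable and time-orientable. It has at most four sheets, and the lifted metric is Zollfrei. Call $g$ **regular** if the transform $L$ of the lifted metric is surjective.

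**Theorem 1.** Let $g_0$ be a Zollfrei metric on a closed connected 3-manifold.

1. On $\widetilde M$, the range of $L$ has finite codimension.
2. The metric $g_0$ is regular in each of the following cases:
   - (a) its lift to $\widetilde M$ has a timelike conformal Killing field;
   - (b) its closed light rays are orientation-reversing loops.
3. If $g_0$ is regular, then for every $h\in\ker L$ there is a Zollfrei deformation $g_s=g_0+sh+O(s^2)$. The metrics $g_s$ are again regular.

The space $M_{2,1}$ satisfies both (a) and (b), so Theorem 1 solves its deformation problem. It also applies to all the examples above. No symmetry of $h$ is required. I do not know whether any non-regular Zollfrei metric exists.

**Corollary 2.** Let $g_0$ be regular.

1. Every finite jet of a symmetric 2-tensor at a point is the jet of the derivative of a Zollfrei deformation of $g_0$.
2. There is a Zollfrei deformation $g_s$ such that, for small $s\ne0$, neither $g_s$ nor its lift to any cover has a nonzero conformal Killing field.

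Green [Gr] proved Blaschke's conjecture that a wiedersehen surface is round. For spacetimes the analogous statement fails.

**Corollary 3.** There are $\iota$-invariant globally hyperbolic metrics on $\mathbb R\times S^2$, arbitrarily $C^\infty$-close to $-dt^2+g_{S^2}$, with the following properties. Every future light ray from every point $p$ passes through $\iota(p)$ and has its first conjugate point there. The metric is not conformally flat and has no nonzero conformal Killing field.

### Method

The starting point is an idea of Stefanov [St] from Lorentzian scattering rigidity. He encodes the null scattering relation by a scalar defining function, obtained from the energy, whose linearization is the light ray transform. In §3 we construct such a function for the condition that all light rays close up.

The main difficulty is to find a tame right inverse of its linearization, since $LL^*$ is not an elliptic pseudodifferential operator. We replace $LL^*$ by an operator that retains only half of the Fourier modes on each circle of null directions. Because the light rays close up, this half controls the other half (Lemma 6).

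We use the following ideas from other work:

- the contact geometry of light rays and cone structures [Lo, HS, MR];
- vertical Fourier analysis [GK, PU];
- velocity averaging [GLPS];
- regularity from a compactness estimate [KN];
- the Nash–Moser scheme with quadratic error, as in [AMN].

We use the tame category of Hamilton [H]. Nonlinear differential operators, composition, and inversion of diffeomorphisms are smooth tame [H, II.2]. If a smooth tame family of linear maps has a continuous tame family of inverses, then the inverses are smooth tame [H, II.3.1.1]. We also use the following result.

**Implicit function theorem** ([H, III.3.3.1], in the form of [AMN, Theorem 5.1 and Corollary 5.2]). Let $F$ be a smooth tame map from a neighbourhood of $z_0$ in a tame Fréchet space to another such space, with $F(z_0)=0$. Suppose there are smooth tame maps $\mathcal R(z)f$, linear in $f$, and $\mathcal E(z)\{f',f\}$, bilinear in $(f',f)$, such that
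$$dF(z)\,\mathcal R(z)f=f+\mathcal E(z)\{F(z),f\}.\tag{1}$$
Then every element of $\ker dF(z_0)$ is the velocity at $z_0$ of a smooth curve in $F^{-1}(0)$.

## 2. The space of light rays

In §§2–6 we work on $\widetilde M$ and call it $M$. Let $\Gamma$ be the finite deck group. For $k\in\Gamma$, put $\varepsilon(k)=1$ if $k$ preserves the time orientation and $\varepsilon(k)=-1$ otherwise.

Write $G_0=g_0^{-1}$. Choose a unit timelike covector field $\beta$ with $k_*\beta=\varepsilon(k)\beta$. Let $\pi:P\to M$ be the unit circle bundle of the oriented Euclidean plane bundle $\beta^\perp$, and let $V$ generate its rotations. Local coordinates $(x,\theta)$ on $P$ will always satisfy $V=\partial_\theta$. The group $\Gamma$ acts on $P$ by $\varepsilon(k)k_*$.

The map $\xi_0(e)=\beta+e$ identifies $P$ with the bundle of null lines. Let $\rho:P\to N$ be the fibration by light rays.

We identify maps $\xi:P\to T^*M$ over $M$ with 1-forms on $P$ that annihilate $V$, by pulling back the Liouville form. Let $X_0$ span $\ker d\rho$, normalized by $d\pi X_0=G_0\xi_0$.

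The geodesic flow preserves the Liouville form on the null cone. Hence $\ker\xi_0$ descends to a cooriented plane field $\mathcal C=\ker\lambda$ on $N$, and
$$\rho^*\lambda=c_0\xi_0,\qquad c_0>0.$$
We choose $\lambda$ so that $k^*\lambda=\varepsilon(k)\lambda$.

Since $d\pi[X_0,V]=-G_0V\xi_0$, the form $\xi_0$ annihilates both $V$ and $[X_0,V]$, and
$$d\lambda\big(d\rho V,\,d\rho[X_0,V]\big)=-c_0\,G_0(V\xi_0,V\xi_0)=-c_0\neq0.\tag{2}$$
So $\lambda$ is a contact form.

Along a fibre $\rho^{-1}(n)$, the vectors $d\rho V$ trace a closed curve in the plane $\mathcal C_n$, with velocity $d\rho[X_0,V]$. By (2), this curve turns monotonically about the origin. Consequently:

**(W)** No nonzero linear form on $\mathcal C_n$ is nonnegative on $d\rho V$ along the whole fibre $\rho^{-1}(n)$.

Call a map $\tau:P\to N$ **Legendrian** if $\lambda(d\tau V)=0$. Property (W) holds uniformly for Legendrian maps that are $C^1$-close to $\rho$.

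Any $\tau$ close to $\rho$ can be written as
$$\tau=\rho\circ\Theta\tag{3}$$
with $\Theta$ a diffeomorphism. To define $\Theta(p)$, lift the short geodesic from $\rho(p)$ to $\tau(p)$ horizontally, starting at $p$, and take the endpoint. We use a fixed $\Gamma$-invariant metric and connection. Then $\tau\mapsto\Theta$ is smooth tame and equivariant.

### A family of Legendrian maps

Fix a $\Gamma$-invariant metric and connection on $\mathcal C$. The curves tangent to $\mathcal C$ with parallel velocity define an exponential map $\exp:\mathcal C\to N$ near the zero section. Let $\mathbf n(p)\in\mathcal C_{\rho(p)}$ be orthogonal to $d\rho V$, with $d\lambda(\mathbf n,d\rho V)=-1$. Let $R_t$ be the Reeb flow, and put
$$\Psi(p,y,t)=R_t\big(\exp(y\,\mathbf n(p))\big).$$

Then $\lambda(\partial_t\Psi)=1$ and $\lambda(\partial_y\Psi)=0$. The function $j(p,y)=-\lambda(d\Psi V)$ does not depend on $t$. It satisfies $j(p,0)=0$ and $\partial_yj(p,0)=1$.

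For small $u\in C^\infty(P)$, solve $j(p,y(p))=Vu(p)$ pointwise and set
$$\sigma_u(p)=\Psi(p,y(p),u(p)).$$
The map $\sigma_u$ is Legendrian, $\sigma_0=\rho$, and every variation satisfies
$$\lambda(\dot\sigma)=\dot u.\tag{4}$$
The construction is smooth tame. It is equivariant for the action $u\mapsto\varepsilon(k)\,u\circ k^{-1}$.

## 3. The defining function

Let $G$ be an inverse metric near $G_0$. Write $G=G_0(S\,\cdot,\cdot)$ and $A=S^{-1/2}$, so that $G(A\,\cdot,A\,\cdot)=G_0$. Near the half of the null cone containing $\xi_0(P)$, introduce coordinates by
$$A^{-1}\xi=\ell\beta+re,\qquad \ell,r>0,\quad e\in P.$$

For any small function $F$ on $P$, define
$$H_{G,F}(\xi)=\tfrac12G(\xi,\xi)-r^2F(e),\qquad \eta(e)=A\big(\sqrt{1-2F(e)}\,\beta+e\big).$$
The zero set of $H=H_{G,F}$ is the cone $\mathbb R_+\eta(P)$. Let $X_H$ be the Hamiltonian vector field. For $v\in C^\infty(P)$, put $\tilde v=r\,v(e)$ and define
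$$D_{G,F}\,v=(X_H\tilde v)\circ\eta,\qquad K_{G,F}\,\dot G=(\partial_GH_{G,F}\cdot\dot G)\circ\eta .$$
These are real differential operators of orders 1 and 0. Their coefficients are smooth functions of the 1-jets of $G$ and $F$. Moreover,
$$K_{G,0}\dot G=\tfrac12\dot G(A\xi_0,A\xi_0).\tag{5}$$

Now let $z=(u,G)$ be near $z_0=(0,G_0)$. The form $\xi=\sigma_u^*\lambda$ annihilates $V$, so we can write
$$A^{-1}\xi(p)=\ell(p)\beta+r(p)\kappa(p).$$
Here $\kappa$ is a diffeomorphism of $P$ over $M$, close to the identity. Our **defining function** $F(z)\in C^\infty(P)$ is the normalized energy of $\xi$:
$$F(z)\circ\kappa=\frac{G(\xi,\xi)}{2r^2}.$$
The map $z\mapsto F(z)$ is smooth tame and equivariant, and $F(z_0)=0$.

Write $H,\eta,D,K$ for the objects above with $F=F(z)$. Put
$$\tau=\sigma_u\circ\kappa^{-1},\qquad c=r\circ\kappa^{-1}.$$
Then $\tau$ is Legendrian and $\tau^*\lambda=c\eta$.

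**Lemma 4.**

1. We have $Dv=c^{-1}X(cv)$, where $X$ is a vector field spanning $\ker d\tau$.
2. If $F(z)=0$, then $G^{-1}$ is Zollfrei, with fibration $\tau$.
3. We have $dF(z)(\dot u,\dot G)=Dv+K\dot G$, where $v=(\dot u/r)\circ\kappa^{-1}$.

*Proof.* Parametrize $\{H=0\}$ by $(p,\chi)\mapsto\chi\xi(p)$, with $\chi>0$. The Liouville form pulls back to $\chi\sigma_u^*\lambda$. Since $d(\chi\lambda)$ is symplectic on $N\times\mathbb R_+$, the field $X_H$ spans $\ker d\sigma_u\times\{0\}$.

This proves (2), because $H=\frac12G(\xi,\xi)$ when $F=0$.

It also shows that $X_H\chi=0$. Let $X$ be the projection to $P$ of $X_H$ along $\eta(P)$. Since $\tilde v=\chi\cdot(cv)(e)$ on the cone and $\chi\circ\eta=1/c$, we obtain (1).

For (3), differentiate the identity $H_{G,F(z)}(\xi(p))=0$. By homogeneity,
$$r^2\,(K\dot G-\dot F)\circ\kappa+\dot\xi(\hat X)=0,$$
where $\hat X\in\ker d\sigma_u$ is the field $X_H$ on $\{\chi=1\}$. Cartan's formula and (4) give
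$$\dot\xi=d\dot u+d\lambda(\dot\sigma,d\sigma_u\,\cdot\,).$$
Therefore $\dot\xi(\hat X)=\hat X\dot u$. Since $\dot u=\tilde v\circ\xi$, this equals $r^2(Dv)\circ\kappa$. ∎

Use the density $\mu=d\mathrm{vol}_{g_0}\,d\theta$ on $P$ and a $\Gamma$-invariant positive density $\nu$ on $N$. Let $dt$ denote time along $X$. There is a unique function $a>0$ on $P$ such that the operator
$$J\phi=a\,\tau^*\phi$$
has adjoint
$$J^*f(n)=\oint_{\tau^{-1}(n)}cf\,dt .$$
Explicitly, $a\mu=c\,dt\,\tau^*\nu$.

By Lemma 4(1), the equation $Dw=f$ is solvable if and only if $J^*f=0$. The operators $J$ and $J^*$, and a solution operator for this equation, are smooth tame in $z$. Indeed, by (3), $X$ is conjugate to a positive multiple of the generator $T$ of a fixed circle action. The fixed operator
$$f\mapsto\frac1{2\pi}\int_0^{2\pi}t\,f\circ e^{tT}\,dt$$
inverts $T$ on functions with zero orbit averages.

Suppose $F(z)=0$. By the proof of Lemma 4, the map $c\eta$ sends each fibre of $\tau$ to a closed orbit of the geodesic flow. So the null geodesics are periodic, with velocity $cG\eta$ and affine time $dt/c$. If $\dot G$ corresponds to the metric variation $h$, then (5) gives
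$$J^*K\dot G=-(\text{a positive function on }N)\cdot Lh .\tag{6}$$

### Fourier modes

For a complex function $U$ on $P$, write $U=\sum U_m$ with $VU_m=imU_m$. We write $\mathcal H_{\ge j}$ for the functions with modes $m\ge j$ and $\Pi_{\ge j}$ for the projection onto them, and similarly for other ranges of modes.

By (5), $K_{G,0}$ maps onto the real functions in $\mathcal H_{[-2,2]}$. It has a pointwise right inverse that is smooth in $G$.

**Lemma 5.** The operator $D_{G,0}$ shifts Fourier modes by at most 2.

*Proof.* Let $Y$ be the Hamiltonian field of $\frac12G(\xi,\xi)$. It maps fibrewise linear functions to quadratic ones. Quadratic functions restrict to elements of $\mathcal H_{[-2,2]}$ on $\{\ell=r=1\}$.

Locally, $\ell$ and $\zeta=re^{i\theta}$ are linear functions. On the cone put $\omega=\zeta/\ell$, so that $\omega^{-1}=\bar\zeta/\ell$. At $\ell=1$,
$$Y\omega/\omega=\omega^{-1}Y\zeta-Y\ell=-\omega\,Y\bar\zeta+Y\ell .$$
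The middle expression has modes in $[-3,2]$ and the last has modes in $[-2,3]$. Hence $Y\omega/\omega\in\mathcal H_{[-2,2]}$. The lemma follows from
$$D_{G,0}\big(f(x)e^{im\theta}\big)=\big(Y(f\ell)+mf\,Y\omega/\omega\big)e^{im\theta}.\qquad∎$$

## 4. A one-sided normal operator

Call $(\tau,a)$ **admissible** if $\tau$ is Legendrian and the pair lies in a fixed small $C^5$-neighbourhood of its value $(\rho,a_0)$ at $z_0$. Constants in this section are uniform over admissible pairs unless stated otherwise. Functions are complex valued. We write $\|\cdot\|_k$ for Sobolev norms and $\|\cdot\|=\|\cdot\|_0$. Note that $\|J\phi\|\asymp\|\phi\|$.

Let $B$ and $\Lambda$ multiply the $m$-th mode by $\max(m+3,0)$ and $1+|m|$ respectively. Define
$$Q=J^*BJ.$$
Then $\langle Q\phi,\phi\rangle=\|B^{1/2}J\phi\|^2$. In particular,
$$Q\phi=0\iff J\phi\in\mathcal H_{\le-3}.\tag{7}$$

If a Fourier multiplier $b$ is Lipschitz as a function of $m$, then
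$$\|[b,f]U\|\le C\|f\|_{C^2}\|U\|.\tag{8}$$
This follows on each fibre from Young's inequality and $\sum_l|l||f_l|\le C\|f\|_{C^2}$. It applies to $B$, $B^{1/2}$ and $\Lambda^{1/2}$.

**Lemma 6.** $\ \|\Lambda^{1/2}J\phi\|^2\le C\big(\langle Q\phi,\phi\rangle+\|\phi\|^2\big)$.

*Proof.* Disintegrate $\mu=\int\mu_n\,d\nu(n)$ along the fibres of $\tau$. By (W), the function
$$\mathcal C_n^*\ni q\longmapsto\int e^{q(d\tau V)}\,d\mu_n$$
is proper and has positive definite Hessian. Let $q_n$ be its minimum point. Define $w>0$ by $w^2=e^{q_n(d\tau V)}$ on $\tau^{-1}(n)$. By the ordinary implicit function theorem, $w$ is smooth and $w^{\pm1}$ are uniformly bounded in $C^2$. The critical point equation is
$$\int w^2\,d\tau V\,d\mu_n=0\quad\text{in }\mathcal C_n.$$

For $W=w\,\tau^*\phi$ we have
$$\langle VW,W\rangle=\int_P w(Vw)|\tau^*\phi|^2\,d\mu+\int_N\bar\phi\;d\phi\Big(\int w^2\,d\tau V\,d\mu_n\Big)d\nu .$$
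The last term vanishes. The first term on the right is real, while the left side is imaginary. Hence $\sum m\|W_m\|^2=0$, and
$$\|\Lambda^{1/2}W\|^2=\|W\|^2+2\sum_{m>0}m\|W_m\|^2\le\|W\|^2+2\|B^{1/2}W\|^2 .$$
Since $W=(w/a)J\phi$, the lemma follows from (8). ∎

**Lemma 7.** For each $\delta>0$ there is $C_\delta$ such that
$$\|\phi\|^2\le\delta\langle Q\phi,\phi\rangle+C_\delta\|\phi\|_{-1}^2 .$$

*Proof.* Suppose not. Then there are admissible pairs $(\tau_j,a_j)$ and functions $\phi_j$ such that $\|\phi_j\|=1$, $\|\phi_j\|_{-1}\to0$, and $\langle Q_j\phi_j,\phi_j\rangle$ is bounded.

Put $U_j=J_j\phi_j$. The norms $\|U_j\|$ are bounded below. We have $U_j\rightharpoonup0$ in $L^2$, because $J_j^*f$ is bounded in $H^1$ for each smooth $f$. By Lemma 6, $\|\Lambda^{1/2}U_j\|$ is bounded. So we reach a contradiction once we show that each fixed mode $(U_j)_m$ tends to zero in $L^2$.

Choose $Y_j$ spanning $\ker d\tau_j$ and $C^4$-close to $X_0$. Then $Y_jU_j=(Y_j\log a_j)U_j$ is bounded in $L^2$. In the charts of a fixed finite atlas, write
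$$Y_j=\mathbf v(x,\theta)\cdot\partial_x+v_4\,\partial_\theta,$$
suppressing $j$ on the right. For $X_0$, the vectors $\mathbf v,\partial_\theta\mathbf v,\partial^2_\theta\mathbf v$ form a basis, and this persists uniformly for $Y_j$. Hence, for $\zeta\ne0$ and small $\gamma>0$,
$$\big|\{\theta:|\mathbf v(x,\theta)\cdot\zeta|\le2\gamma|\zeta|\}\big|\le C\gamma^{1/2}.\tag{9}$$

Take a finite partition $\sum\psi_i^2=1$ on $M$ whose supports have diameter at most $\gamma^2$. Fix $i$ and a point $x_i\in\operatorname{supp}\psi_i$. Put $W=\psi_iU_j$ and $\mathbf v_*(\theta)=\mathbf v(x_i,\theta)$. Then
$$\mathbf v_*\cdot\partial_xW=\operatorname{div}_xW^{(1)}+\partial_\theta W^{(2)}+W^{(3)},\tag{10}$$
where $W^{(1)}=(\mathbf v_*-\mathbf v)W$, $W^{(2)}=-v_4W$, and
$$\|W^{(1)}\|\le C\gamma^2\|W\|,\qquad\|W^{(2)}\|+\|W^{(3)}\|\le C_\gamma .$$

Take the Fourier transform in $x$. Split the $\theta$-integral defining $\widehat W_m(\zeta)$ with a smooth cutoff in the variable $\mathbf v_*\cdot\zeta/(\gamma|\zeta|)$, equal to 1 on $[-1,1]$ and supported in $[-2,2]$. On the first part use (9) and Cauchy–Schwarz. On the second, divide the transform of (10) by $i\mathbf v_*\cdot\zeta$ and integrate by parts in $\theta$. With norms taken in $L^2(d\theta)$, this gives
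$$|\widehat W_m(\zeta)|\le C\gamma^{1/4}\|\widehat W(\zeta)\|+\frac C\gamma\|\widehat W^{(1)}(\zeta)\|+\frac{C_{\gamma,m}}{|\zeta|}\big(\|\widehat W^{(2)}(\zeta)\|+\|\widehat W^{(3)}(\zeta)\|\big).$$

The integral of $|\widehat W_m|^2$ over $|\zeta|\ge R$ is therefore at most $C\gamma^{1/2}\|W\|^2+C_{\gamma,m}R^{-2}$. The integral over $|\zeta|\le R$ tends to zero as $j\to\infty$, by weak convergence and dominated convergence. Summing over $i$ and letting $R\to\infty$, we get
$$\limsup_j\|(U_j)_m\|^2\le C\gamma^{1/2}.$$
Since $\gamma$ is arbitrary, the proof is complete. ∎

Put $\mathfrak n_k=1+\|(\tau,a)\|_{C^{k+5}}$, and let $Q_0$ be the operator of $(\rho,a_0)$.

**Proposition 8.**

1. The operator $Q:C^\infty(N)\to C^\infty(N)$ has finite-dimensional kernel. Its range is the $L^2$-orthogonal complement of the kernel in $C^\infty(N)$.
2. If $Q_0$ is injective, then $Q$ is bijective for all admissible pairs in some $C^5$-neighbourhood of $(\rho,a_0)$. On this neighbourhood, for every $k\ge0$,
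$$\|Q^{-1}f\|_k\le C_k\big(\|f\|_k+\mathfrak n_k\|f\|\big).$$

*Proof.* **Step 1: commutators.** Fix vector fields $Z_1,\dots,Z_l$ spanning $TN$. We may take $\|\phi\|_k^2=\sum\|Z^\alpha\phi\|^2$, where the sum is over words of length at most $k$.

Lift each $Z=Z_i$ through $\tau$ to a field $\hat Z$ in a fixed complement of $\ker d\rho$. Then
$$JZ=(\hat Z-\hat Z\log a)J,\qquad ZJ^*=J^*\big(\hat Z+\operatorname{div}\hat Z+\hat Z\log a-\tau^*\!\operatorname{div}Z\big).$$
For a word of length $k$, it follows that $JZ^\alpha=\mathcal AJ$ and $Z^\alpha J^*=J^*(\mathcal A+\mathcal A')$. Here $\mathcal A$ and $\mathcal A'$ are differential operators of orders $k$ and at most $k-1$. Thus
$$[Z^\alpha,Q]=J^*\big([\mathcal A,B]+\mathcal A'B\big)J.$$

By the Leibniz rule and interpolation, the coefficients of order $j$ in $\mathcal A$, and of order $j-1$ in $\mathcal A'$, have $C^2$-norm at most $C_k\mathfrak n_{k-j}$. The operator $B$ commutes with coordinate derivatives and maps $H^j$ to $H^{j-1}$. Using (8), the chain rule and interpolation, we obtain
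$$\|[Z^\alpha,Q]\phi\|\le C_k\sum_{j\le k}\mathfrak n_{k-j}\|J\phi\|_j\le C_k\sum_{j\le k}\mathfrak n_{k-j}\|\phi\|_j\le C_k\big(\|\phi\|_k+\mathfrak n_k\|\phi\|\big).\tag{11}$$

**Step 2: an a priori estimate.** Let $\Delta\ge0$ be a Laplacian on $N$ that is symmetric for $\nu$. Put $Q_\epsilon=Q+\epsilon(1+\Delta)$ for $0<\epsilon\le1$. We have
$$\sum_{|\alpha|\le k}\operatorname{Re}\langle Z^\alpha(1+\Delta)\phi,Z^\alpha\phi\rangle\ge c_k\|\phi\|_{k+1}^2-C_k\|\phi\|_{k+1}\|\phi\|_k\ge-C_k'\|\phi\|_k^2 .$$
Together with (11), this gives
$$\sum_{|\alpha|\le k}\langle QZ^\alpha\phi,Z^\alpha\phi\rangle\le\big(\|Q_\epsilon\phi\|_k+C_k\|\phi\|_k+C_k\mathfrak n_k\|\phi\|\big)\|\phi\|_k .$$

Apply Lemma 7 to each $Z^\alpha\phi$, with its small constant chosen depending on $k$. Interpolate the resulting term $\|\phi\|_{k-1}$ between $\|\phi\|_k$ and $\|\phi\|$, and absorb. For all $k\ge1$ and $\delta>0$ we get
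$$\|\phi\|_k\le\delta\|Q_\epsilon\phi\|_k+C_{k,\delta}\,\mathfrak n_k\|\phi\|.\tag{12}$$
The constant is independent of $\epsilon$, and the same estimate holds with $Q$ in place of $Q_\epsilon$. The neighbourhood of admissible pairs does not depend on $k$.

**Step 3: solvability.** Fix an admissible pair. Constants in this step may depend on it. The operator $Q$ maps $H^{k+1}$ to $H^k$. Hence $Q_\epsilon+1:H^{k+2}\to H^k$ is Fredholm of index zero, and it is bijective by positivity.

For smooth $f$, the solutions of $(Q_\epsilon+1)\phi_\epsilon=f$ satisfy $\|\phi_\epsilon\|\le\|f\|$. By (12) they are bounded in every $H^k$. Letting $\epsilon\to0$ shows that $Q+1$ is bijective on $C^\infty(N)$.

Its inverse $\mathcal T$ is $L^2$-symmetric. By (12), it satisfies $\|\mathcal Tf\|_k\le\delta\|f\|_k+C_{k,\delta}\|f\|$ for every $\delta>0$. So $\mathcal T$ extends to a compact operator on $H^k$ for each $k\geq1$, and $1-\mathcal T$ has index zero there.

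As $k$ increases, the dimension of the kernel of $1-\mathcal T$ cannot increase. By density, the dimension of the cokernel cannot decrease. Both are therefore constant, and the kernel consists of smooth functions. By symmetry, the range is the orthogonal complement of the kernel. A solution with smooth right side lies in every $H^k$, since it is unique modulo the kernel. As $1-\mathcal T=Q\mathcal T=\mathcal TQ$ on smooth functions, (1) follows.

**Step 4: uniformity.** Suppose $Q_0$ is injective, hence surjective. We claim that $\langle Q\phi,\phi\rangle\ge c\|\phi\|^2$ near $(\rho,a_0)$, for some $c>0$.

Otherwise there are pairs converging to $(\rho,a_0)$ in $C^5$ and functions with $\|\phi_j\|=1$ and $\langle Q_j\phi_j,\phi_j\rangle\to0$. By Lemma 7 and Rellich's theorem, a subsequence has a weak limit $\phi\ne0$. For smooth $\psi$, Cauchy–Schwarz for the nonnegative forms $Q_j$ gives
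$$\langle\phi,Q_0\psi\rangle=\lim\langle\phi_j,Q_j\psi\rangle=0.$$
This contradicts the surjectivity of $Q_0$. The claim, part (1) and (12) prove (2). ∎

## 5. The right inverse

Let $z$ be near $z_0$ and let $f\in C^\infty(P)$ be real. Suppose that $\phi$ solves $Q\phi=J^*f$. Then $J^*(f-BJ\phi)=0$, so we can solve
$$Dw=f-BJ\phi .$$
Write $D^0=D_{G,0}$ and $K^0=K_{G,0}$. Define a real function $v$ and a tensor $\dot G$ by
$$v=2\operatorname{Re}\Pi_{\le-1}w,\qquad K^0\dot G=\Pi_{[-2,2]}(f-D^0v),$$
using the pointwise right inverse of $K^0$.

We have $v-w\in\mathcal H_{\ge0}$, so $D^0(v-w)\in\mathcal H_{\ge-2}$ by Lemma 5. Also $BJ\phi\in\mathcal H_{\ge-2}$. Therefore
$$\Pi_{\le-3}(D^0v-f)=-\Pi_{\le-3}(D-D^0)w .$$
The function $D^0v+K^0\dot G-f$ is real and has no modes in $[-2,2]$. So it equals twice the real part of the expression above. We conclude that
$$Dv+K\dot G=f+(D-D^0)v+(K-K^0)\dot G-2\operatorname{Re}\Pi_{\le-3}(D-D^0)w.\tag{13}$$

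**Lemma 9.** The range of $L$ at $g_0$ has finite codimension. Moreover, $L$ is surjective if and only if $Q_0$ is injective.

*Proof.* At $z_0$, (13) reads $f=Dv+K\dot G$, so $J^*f=J^*K\dot G$. The map $J^*$ is onto. By Proposition 8(1), the range of $J^*K$ thus contains every real smooth function orthogonal to $\ker Q_0$. By (6), this gives finite codimension, and surjectivity when $Q_0$ is injective.

Conversely, suppose $Q_0\phi=0$. By (7), $J\phi$ is orthogonal to every $K\dot G$. So $\phi$ is orthogonal to the range of $J^*K$, and it vanishes if $L$ is onto. ∎

## 6. Proof of Theorem 1

Part 1 is contained in Lemma 9.

**Part 2(a).** By (6), surjectivity of $L$ is conformally invariant. After rescaling the metric, we may assume that the given field is a unit timelike Killing field. Take $\beta$ dual to it, and apply §§2–5 with the trivial group in place of $\Gamma$.

The momentum $\ell$ is now conserved. Hence $D=X_0$ at $z_0$, and $X_0c_0=0$. The Liouville measure on the null cone is $d\mathrm{vol}\,d\ell\,d\theta$, so $\mu$ is $X_0$-invariant. It follows that $X_0a_0=0$.

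Suppose that $Q_0\phi=0$ with $\phi\ne0$. By (7),
$$\overline{J\phi}=\rho^*\psi\in\mathcal H_{\ge3}$$
for some nonzero $\psi\in C^\infty(N)$. Choose $n$ where $|\psi|$ is maximal, and let $p\in\rho^{-1}(n)$.

On the $\pi$-fibre through $p$, the function $\rho^*\psi$ is the boundary value of a holomorphic function on the unit disc. This function vanishes at the centre and has its maximum modulus at $p$. By the Schwarz lemma, the outward derivative of the logarithm of its modulus at $p$ is at least 1. By the Cauchy–Riemann equations,
$$(d\arg\psi)_n(d\rho V_p)\ge1 .$$
This holds for every $p\in\rho^{-1}(n)$, contradicting (W). So $Q_0$ is injective, and Lemma 9 applies.

**Part 2(b).** Going once around a closed light ray of the original manifold defines an element $k\in\Gamma$. It preserves the time orientation and reverses the orientation, so it reverses $V$. It maps each lifted light ray to itself, so it acts trivially on $N$.

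At $z_0$, every function $J\phi$ is therefore $k$-invariant. But $k$ exchanges $\mathcal H_{\le-3}$ and $\mathcal H_{\ge3}$. By (7), $Q_0$ is injective.

**Part 3.** By Lemma 9 and Proposition 8, $Q$ is invertible for $z$ near $z_0$, with tame estimates. These estimates and the resolvent identity show that $Q^{-1}$ is continuous in $z$. So it is smooth tame.

In §5 take $\phi=Q^{-1}J^*f$, and set
$$\mathcal R(z)f=(r\cdot v\circ\kappa,\ \dot G).$$
This map is smooth tame and linear in $f$. By Lemma 4(3), the left side of (13) is $dF(z)\mathcal R(z)f$.

Taylor's formula gives
$$D-D^0=\int_0^1(\partial_FD)_{G,\,tF(z)}\cdot F(z)\,dt,$$
and likewise for $K-K^0$. So the error in (13) has the form $\mathcal E(z)\{F(z),f\}$, with $\mathcal E$ smooth tame and bilinear. This is (1).

Now restrict to $\Gamma$-invariant $z$ and $f$. The invariant subspaces are tame direct summands. At invariant $z$, the map $dF(z)$ commutes with averaging over $\Gamma$. So (1) persists on these subspaces after we average $\mathcal R$ and $\mathcal E$.

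Let $h\in\ker L$ on the original manifold, and let $\dot G$ be the corresponding invariant variation of $G_0$. By (6), $J^*K\dot G=0$. We can therefore solve $Dv=-K\dot G$. After averaging, this gives an invariant vector $(\dot u,\dot G)\in\ker dF(z_0)$.

The implicit function theorem yields a smooth invariant curve $(u_s,G_s)$ in $F^{-1}(0)$ with this velocity. By Lemma 4(2), the metrics $g_s=G_s^{-1}$ form a Zollfrei deformation with derivative $h$. The diffeomorphisms $\Theta_s$ in (3) are $\Gamma$-equivariant, so the fibrations descend to the original manifold.

Finally, (13) has no error term at $(u_s,G_s)$. So $J^*K$ is onto there, and $g_s$ is regular by (6). ∎

## 7. Proofs of the corollaries

We return to the original manifold. If $g_0$ is regular, averaging over $\Gamma$ shows that $L$ is surjective there too.

**Proof of Corollary 2(1).** By Theorem 1, it suffices to show that $\ker L$ maps onto the space of $k$-jets at $x$. Suppose that a nonzero linear functional $\mathfrak l$ on these jets vanishes on $\ker L$. By the open mapping theorem, $\mathfrak l=\mathfrak l'\circ L$ for a continuous functional $\mathfrak l'$ on $C^\infty(N)$.

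Let $d$ be the order of $\mathfrak l$. Its principal symbol is a nonzero polynomial, so it is nonzero at some timelike covector. Hence we can choose a real function $\psi$ and a tensor $h_0$, with $d\psi$ timelike on $\operatorname{supp}h_0$, such that
$$|\mathfrak l(e^{iR\psi}h_0)|\asymp R^d\quad\text{as }R\to\infty.$$
On the other hand, $d\psi(\dot\gamma)\ne0$ along every light ray in $\operatorname{supp}h_0$. Integration by parts gives $L(e^{iR\psi}h_0)\to0$ in $C^\infty(N)$. This is a contradiction. ∎

**Proof of Corollary 2(2).** Fix coordinates near $x$. The space of $k$-jets of symmetric 2-tensors at a point has dimension $6\binom{k+3}3=k^3+O(k^2)$.

Suppose a metric has a conformal Killing field that is nonzero at that point. Straightening the field shows that the metric is locally $f\,\Phi^*g'$. Here $f$ is a function, $\Phi$ is a chart centred at the point, and the coefficients of $g'$ depend on only two variables. Its $k$-jet is therefore a polynomial function of at most
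$$\binom{k+3}3+3\binom{k+4}3+6\binom{k+2}2=\tfrac23k^3+O(k^2)$$
parameters. For large $k$, all such jets thus lie in the zero set of a nonzero polynomial $\mathfrak p$. By translation, the same polynomial works at all nearby points.

Let $\mathfrak p_d$ be the lowest nonzero homogeneous term in the expansion of $\mathfrak p$ at $j^k_xg_0$. By part 1, there is a Zollfrei deformation whose derivative $h$ satisfies $\mathfrak p_d(j^k_xh)\ne0$. For small $s\ne0$,
$$\mathfrak p(j^k_xg_s)=s^d\,\mathfrak p_d(j_x^kh)+O(s^{d+1})\ne0 .$$
The same inequality then holds at all points near $x$. So every local conformal Killing field of $g_s$ vanishes near $x$. On a connected 3-manifold, a conformal Killing field that vanishes on an open set vanishes identically. This applies to every connected cover. ∎

**Proof of Corollary 3.** Apply Corollary 2(2) to $M_{2,1}$ and lift $g_s$ to $\mathbb R\times S^2$. Its light cones are uniformly close to the standard ones, so $t$ is a Cauchy time function.

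The closed light rays of $g_s$ are homotopic to those of $g_0$. Hence every lifted future ray through $p$ passes through $\iota(p)$.

Two points of a ray are conjugate exactly when the corresponding vectors $d\tau V\in\mathcal C_n$ are proportional. By (2), applied to $g_s$, these vectors turn monotonically. From $p$ to $\iota(p)$ they turn by a multiple of $\pi$. By continuity in $s$, the angle is $\pi$. So $\iota(p)$ is the first conjugate point.

By the preceding proof, $g_s$ has no nonzero local conformal Killing fields near $x$. In particular it is not conformally flat. ∎

## References

[ABB] L. Asselle, G. Benedetti, M. Berti, *Zoll magnetic systems on the two-torus: a Nash–Moser construction*, arXiv:2304.02765.

[AMN] L. Ambrozio, F. C. Marques, A. Neves, *Riemannian metrics on the sphere with Zoll families of minimal hypersurfaces*, arXiv:2112.01448.

[BP] J. Bohr, G. P. Paternain, *Zoll magnetic structures and ruled surfaces*, arXiv:2606.25173.

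[GLPS] F. Golse, P.-L. Lions, B. Perthame, R. Sentis, *Regularity of the moments of the solution of a transport equation*, J. Funct. Anal. 76 (1988).

[Gr] L. W. Green, *Auf Wiedersehensflächen*, Ann. of Math. 78 (1963).

[G76] V. Guillemin, *The Radon transform on Zoll surfaces*, Adv. Math. 22 (1976).

[G89] V. Guillemin, *Cosmology in (2+1)-dimensions, cyclic models, and deformations of $M_{2,1}$*, Ann. of Math. Studies 121, Princeton, 1989.

[GK] V. Guillemin, D. Kazhdan, *Some inverse spectral results for negatively curved 2-manifolds*, Topology 19 (1980).

[H] R. S. Hamilton, *The inverse function theorem of Nash and Moser*, Bull. Amer. Math. Soc. 7 (1982).

[HS] J. Holland, G. Sparling, *Causal geometries and third-order ordinary differential equations*, arXiv:1001.0202.

[KN] J. J. Kohn, L. Nirenberg, *Non-coercive boundary value problems*, Comm. Pure Appl. Math. 18 (1965).

[LM] C. LeBrun, L. J. Mason, *Zoll manifolds and complex surfaces*, J. Differential Geom. 61 (2002).

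[Lo] R. J. Low, *The space of null geodesics*, Nonlinear Anal. 47 (2001).

[MR] A. Marín-Salvador, R. Rubio, *On the space of null geodesics of a spacetime: the compact case, Engel geometry and retrievability*, arXiv:2112.06955.

[PU] L. Pestov, G. Uhlmann, *Two dimensional compact simple Riemannian manifolds are boundary distance rigid*, Ann. of Math. 161 (2005).

[St] P. Stefanov, *The Lorentzian scattering rigidity problem and rigidity of stationary metrics*, arXiv:2212.13213.

[Su] S. Suhr, *A counterexample to Guillemin's Zollfrei conjecture*, arXiv:1302.2496.
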